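\documentclass{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ii}{\mathrm{i}}
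\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title[Free transport along Dehn fillings]{Free transport along Dehn fillings, and torsion groups that generate the free group factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 46L54; Secondary: 46L10, 20F67, 20F50}

\begin{abstract}
We show that there is a two-generator infinite simple torsion group whose von Neumann algebra is isomorphic to the free group factor $L(\F_2)$. In fact there are continuum many such groups, and the non-commutative laws of their generators come arbitrarily close to the law of two free Haar unitaries in the Biane--Voiculescu--Wasserstein distance. Thus a group factor does not remember whether the group has a free subgroup, or even an element of infinite order. The proof is based on a free transport theorem for a class of hyperbolic groups that contains the free groups. For a group in this class, imposing a relation $w^n = e$ with $n$ large gives another group in the class, and the two group factors are isomorphic by a map that moves the generators by $O(1/n)$.
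\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and motivation}

A basic problem of free transport theory is to decide which non-commutative laws can be obtained from a free semicircular family by an invertible change of variables, that is, which laws generate a free group factor. Guionnet and Shlyakhtenko \cite{GS2014} constructed such changes of variables for small perturbations of the semicircular law, and \cite{DGS2016} treats a class of convex potentials. In their work on duality for the Wasserstein distance of Biane and Voiculescu \cite{BV2001}, Gangbo, Jekel, Nam, and Shlyakhtenko \cite{GJNS} identified the variety of $\mathrm{II}_1$ factors as a basic obstruction to going further. Their most extreme examples come from small cancellation theory. A hyperbolic group with property (T) can have uncountably many simple quotients, and the laws of the generators in these quotients are uniformly separated in Wasserstein distance \cite[\S 5.5]{GJNS}.

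This paper shows that the same kind of construction has the opposite effect when it starts from a free group. The quotients can be kept close in Wasserstein distance, and their laws can be transported invertibly to one another.

The groups $\Gamma$ previously known to give a free group factor are close to free groups. They include free products of infinite amenable groups, by Dykema's theorem \cite{Dykema1993}. Recently Shlyakhtenko \cite{Shl2026} added the closed orientable surface groups of genus at least two and many other Fuchsian groups, and OpenAI \cite{OpenAI2026} proved that the factors $L(\F_k)$, $2 \leq k \leq \infty$, are all isomorphic. Each of these groups contains $\F_2$. It is natural to ask whether this is forced, in the spirit of von Neumann's problem on free subgroups of non-amenable groups. We show that it is not.

On the group-theoretic side, the closest earlier result is due to Osin and Thom \cite{OT2013}, who built finitely generated simple groups with positive first $\ell^2$-Betti number by repeatedly killing large powers in hyperbolic groups. We follow their scheme, including their device for achieving simplicity. The new point is that the whole von Neumann algebra survives each step.

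\subsection{Main results}

We write $L(G)$ for the von Neumann algebra of a group $G$, with canonical unitaries $\lambda_g$, trace $\tau$, operator norm $\norm{\cdot}_\infty$, and $L^2$ norm $\norm{\cdot}_2$. A \emph{torsion group} is a group in which every element has finite order.

\begin{theorem} \label{thm:main}
Let $\F_2 = \ip{a_1,a_2}$ and $\epsilon > 0$. There are continuum many pairwise non-isomorphic infinite simple torsion groups $\Gamma = \ip{g_1,g_2}$ for which there is an isomorphism
\[
\Phi: L(\Gamma) \to L(\F_2) \quad \text{with} \quad \norm{\Phi(\lambda_{g_j}) - \lambda_{a_j}}_2 < \epsilon \text{ for } j = 1,2.
\]
The proof is in \S \ref{subsec:limit}.
\end{theorem}

In the language of \cite{GJNS}, the law of the real and imaginary parts of $\lambda_{g_1}, \lambda_{g_2}$ is within Wasserstein distance $\sqrt{2}\,\epsilon$ of the corresponding law for $\F_2$, through a coupling in which each tuple generates the algebra of the other. The groups $\Gamma$ also share with $\F_2$ every property that depends only on the group factor. For instance, they are non-amenable and hyperlinear, they have the Haagerup property \cite{Choda1983}, and they are weakly amenable with constant $1$ \cite{CH1989}.

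The groups $\Gamma$ are limits of hyperbolic groups in the following class. Let $G$ have a finite symmetric generating set $S$, with word length $|\cdot|$ and word metric $d$. For a function $c$ on $G$, let $\norm{c}_\lambda$ be the norm of convolution by $c$ on $\ell^2(G)$. If $f \geq 0$ is finitely supported and symmetric and $\norm{f}_\lambda < 1$, we call $\sG_f = \sum_{k \geq 0} f^{*k}$ a \emph{subcritical Green function}. Let $\cE(G)$ be the set of functions $c: G \to \R$ such that $|c| \leq C \sG_f$ for some such $f$ and some $C$. For $u: G \to \R$, put $|\nabla u|(z) = \max_{s \in S} |u(zs) - u(z)|$.

\begin{definition} \label{def:subcritical}
A non-elementary hyperbolic group $G$ (with its generating set) is \emph{subcritical} if there are $\rho \in \cE(G)$ and $D > 0$ with the following property. Whenever $e$ lies on a geodesic $[a,b]$ and $|a|, |b| \geq D$, there is $u: G \to \R$ with $u(a) = 0$, $u(b) = 1$, and $|\nabla u| \leq \rho$.
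\end{definition}

This strengthens the condition that functions of finite Dirichlet energy separate the boundary, which is related to conformal dimension \cite{BK2015}. Non-elementary virtually free groups are subcritical. Indeed, their Cayley graphs are quasi-trees, so a fixed ball around $e$ separates $a$ from $b$, and we may take for $u$ the indicator function of the component of $b$.

For $w \in G$ of infinite order, let $E(w)$ be the maximal virtually cyclic subgroup containing $w$. Some power of $w$ generates a normal subgroup of $E(w)$. Recall that a group is \emph{ICC} if it is infinite and its nontrivial conjugacy classes are infinite.

\begin{theorem} \label{thm:filling}
Let $G$ be a subcritical ICC hyperbolic group. Let $w \in G$ have infinite order, and assume that $\ip{w}$ is normal in $E = E(w)$. Let $h \in E$ act on $A = L^\infty[-\pi,\pi]$ trivially if $hwh^{-1} = w$ and by reflection otherwise. There is a constant $C$ such that the following hold for all large $n$, where $\bar G = G / \ip{\!\ip{w^n}\!}$ and bars denote images in $\bar G$.
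\begin{enumerate}[(1)]
\item $\bar G$ is a subcritical ICC hyperbolic group.
\item There is an isomorphism $\Psi: L(G) \to L(\bar G) *_{L(\bar E)} (A \rtimes \bar E)$ with $\norm{\Psi(\lambda_s) - \lambda_{\bar s}}_\infty \leq C/n$ for $s \in S$.
\item There is an isomorphism $\Phi: L(\bar G) \to L(G)$ with $\norm{\Phi(\lambda_{\bar s}) - \lambda_s}_2 \leq C/n$ for $s \in S$.
\end{enumerate}
The proof is completed in \S \ref{subsec:absorption}.
\end{theorem}

The group $\bar G$ is called a \emph{Dehn filling} of $G$. As examples, for all large $n$ the group $\ip{a,b \mid [a,b]^n}$ and the triangle group $\ip{a,b \mid a^p, b^q, (ab)^n}$, with $p \geq 2$ and $q \geq 3$ fixed, give free group factors. These belong to the two families of Fuchsian groups left open in \cite{Shl2026}. The theorem of \cite{OpenAI2026} is used only to deduce (3) from (1) and (2).

\subsection{Organization}

\begin{itemize}
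\item In \S \ref{sec:background}, we collect facts about Green functions, hyperbolic groups, and free products.
\item In \S \ref{sec:flattening}, we modify a function on $G$ so that it becomes constant near both ends of every translate of the axis of $w$.
\item In \S \ref{sec:inheritance}, we use this to show that Dehn fillings remain subcritical.
\item In \S \ref{sec:transport}, we use it again to construct a vector field whose flow is the transport map $\Psi$.
\item In \S \ref{sec:isomorphisms}, we prove the main theorems, and \S \ref{sec:remarks} discusses their limitations.
\end{itemize}

\subsection{Motivation from a free generator}

Suppose that $G = \F_2$ and $w = a_1$. Round the spectrum of $\lambda_w$ to the nearest $n$th root of unity. This moves $\lambda_w$ by at most $\pi/n$ and produces a copy of $L(\Z/n\Z * \Z)$. The discarded information is the Haar unitary $\lambda_w^n$, which generates $A$. This is Theorem \ref{thm:filling} (2) in the simplest case.

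For general $w$, we run the process backwards. We start from $L(\bar G)$ and $A$, and deform the generators so that $w^n$ moves from $1$ to a Haar unitary in $A$. It helps to picture the generators as a connection on the Cayley graph of $\bar G$, with trivial holonomy around each cycle labeled $w^n$. We can change the holonomy around one cycle by bending the connection along a ``wall'' that starts at that cycle, much as in \cite{JM1987}. If the wall never winds around another cycle, the effect on the law can be computed exactly. All cycles must be treated at once, and infinitely many walls cross each edge. Their contributions are not absolutely summable, but they are square summable, and free independence makes this sufficient.

\section{Background on hyperbolic groups and free products} \label{sec:background}

Until \S \ref{subsec:limit}, we keep $G$, $w$, $E$, and $A$ as in Theorem \ref{thm:filling}, and write $R = \ip{\!\ip{w^n}\!}$. Constants denoted by $C$ may change from line to line, but they never depend on $n$.

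\subsection{Green functions}

We use without comment that $0 \leq c \leq c'$ implies $\norm{c}_\lambda \leq \norm{c'}_\lambda$.

\begin{lemma} \label{lem:Green}
\begin{enumerate}[(1)]
\item If $c \in \cE(G)$, then $|c| \leq C \sG_f$ for some $f$ with $\norm{f}_\lambda < 1/4$ and $S \subseteq \supp f$.
\item $\cE(G)$ is closed under sums and convolution, and contains the finitely supported functions.
\item If $0 \leq c \in \cE(G)$ and $\norm{c * c}_\lambda < 1/10$, then $\sum_{k \geq 0} c^{*k} \in \cE(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\sG_{f_0} = p * \sG_{f_0^{*k}}$ with $p = \sum_{j<k} f_0^{*j}$. Take $f = f_0^{*k} + \epsilon(p + 1_S)$ with $k$ large and $\epsilon$ small. Then $\sG_{f_0} \leq \epsilon^{-1} f * \sG_f \leq \epsilon^{-1} \sG_f$.

(2) Use (1) and the fact that $\sG_{f_1}$, $\sG_{f_2}$, and $\sG_{f_1} * \sG_{f_2}$ are bounded by $\sG_{f_1+f_2}$. Also, $\sG_f > 0$ everywhere when $S \subseteq \supp f$.

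(3) By (2), we may replace $c$ by $c * c$ and assume $\norm{c}_\lambda < 1/10$. Let $c \leq C\sG_{f_0}$ with $C \geq 1$. Put $c_0 = \min(c, C\sum_{j<k} f_0^{*j})$ and $f_1 = C \sum_{k \leq j < 2k} f_0^{*j}$, with $k$ so large that $\norm{f_1}_\lambda < 1/10$. Then $c \leq c_0 + \sum_{j \geq 1} f_1^{*j}$. In the sum of all powers of the right side, a word in $c_0, f_1$ with $m$ letters $f_1$ occurs at most $2^m$ times. So $\sum_k c^{*k} \leq \sG_f$, where $f(x) = c_0(x) + c_0(x^{-1}) + 2f_1(x)$.
\end{proof}

Let $\sG = \sG_f$ be a subcritical Green function with $S \subseteq \supp f$. It is symmetric, it decays exponentially, and $\sG(xs) \leq C \sG(x)$ for $s \in S$. Ancona's inequality \cite{Ancona1988}, \cite[\S 27]{Woess2000} states that $\sG(z) \leq C \sG(x) \sG(x^{-1}z)$ when $x$ lies on a geodesic $[e,z]$. Summing along the geodesic gives
\begin{equation} \label{eq:Ancona}
\sum_{z' \in [x,z]} \sG(z') \leq C \sG(x) \quad \text{for } x \in [e,z].
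\end{equation}

\subsection{Lines and projections}

The group $E$ acts properly by isometries on $\R$, with $w$ acting as translation by $1$. Let $\ell(h)$ be the image of $0$ under $h \in E$. We call the cosets $y \in G/E$ \emph{lines}. Choose an $E$-equivariant nearest point projection $p_E: G \to E$, and put
\[
p_{xE}(z) = x\, p_E(x^{-1}z), \qquad q_y = p_y(e), \qquad \pi_y(z) = \ell(q_y^{-1} p_y(z)).
\]
Thus $\pi_y$ is a signed coordinate along $y$ with $\pi_y(e) = 0$. We have $\pi_y(z) = \pi_E(q_y^{-1}z)$ and $\pi_E(w^jz) = \pi_E(z) + j$. The quantity $|\pi_y(a) - \pi_y(b)|$ is unchanged when $y$, $a$, $b$ are translated by the same element.

Since $E$ is quasiconvex and almost malnormal, there are constants $\Delta \geq 1$ and $\nu > 0$ with the following standard properties; see e.g.\ \cite{BBF2015,DGO2017}.
\begin{enumerate}[(L1)]
\item $|\pi_y(a) - \pi_y(b)| \leq \Delta\, d(a,b)$.
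\item (Behrstock's inequality.) If $y \neq y'$ and $z \in G$, then $|\pi_y - \pi_y(z)| \leq \Delta$ on all of $y'$, or $|\pi_{y'} - \pi_{y'}(z)| \leq \Delta$ on all of $y$.
\item Let $J$ be the interval with endpoints $\pi_y(a)$ and $\pi_y(b)$. On any geodesic $[a,b]$, the function $\pi_y$ stays within $\Delta$ of $J$. If $J$ has length at least $\Delta$, then each $x \in y$ with $\pi_y(x) \in J$ is within $\Delta$ of $[a,b]$.
\item $\bigl| |h| - \nu |\ell(h)| \bigr| \leq \Delta$ for $h \in E$.
\end{enumerate}

\subsection{Dehn fillings}

\begin{theorem} \label{thm:Dehn}
For all large $n$, the following hold.
\begin{enumerate}[(1)]
\item $\bar G$ is hyperbolic and $R \cap E = \ip{w^n}$.
\item For each $r \in R \setminus \{e\}$, a geodesic $[e,r]$ passes within $C$ of two points $x$ and $xw^j$ with $|j| \geq 0.95n$.
\item There is a set $T$ of representatives for $G/ER$ such that $R$ is the free product of the groups $x\ip{w^n}x^{-1}$, $x \in T$.
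\end{enumerate}
\end{theorem}

For (1), see \cite{Olshanskii1993,Delzant1996,Osin2007}. Statement (2) is the Greendlinger lemma for small cancellation over hyperbolic groups \cite[\S 4, \S 6]{Olshanskii1993}. Statement (3) is the Cohen--Lyndon property, due to Sun \cite{Sun2020}; it was used in a different way for von Neumann algebras in \cite{CIOS2023}. From (2), (L1), and (L3), for large $n$,
\begin{equation} \label{eq:Greendlinger}
a \neq b \text{ and } \bar a = \bar b \quad \implies \quad |\pi_y(a) - \pi_y(b)| \geq 0.9n \text{ for some line } y.
\end{equation}
In particular, $G \to \bar G$ is injective on any fixed ball once $n$ is large.

\subsection{Free products of traces}

\begin{lemma} \label{lem:conjugating}
Let $H$ be the free product of non-cyclic abelian groups $H_\eta$, $\eta \in I$. Let $\varphi$ be the free product of normalized positive definite functions on the $H_\eta$. If $\alpha$ is an automorphism of $H$ whose restriction to each $H_\eta$ is conjugation by some $h_\eta \in H$, then $\varphi \circ \alpha = \varphi$.
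\end{lemma}

\begin{proof}
First let $I$ be finite. A \emph{partial conjugation} conjugates one factor $H_\eta$ by an element of another factor $H_{\eta'}$ and fixes all factors other than $H_\eta$. It is inner on $H_\eta * H_{\eta'}$, so it preserves $\varphi$. By the theorem of Fouxe-Rabinovitch (see \cite{Gilbert1987}), $\alpha$ is a product of partial conjugations and an automorphism that maps each factor onto a factor. The latter is the identity, since $\alpha$ acts trivially on the abelianization.

In general, let $I_0 \subseteq I$ be finite, and write $H_{I_0}$ for the corresponding free product. Choose a finite $I_1 \supseteq I_0$ with $h_\eta \in H_{I_1}$ for $\eta \in I_0$. The group $\alpha(H_{I_0})$ is a free factor of $H$. By the Kurosh subgroup theorem, it is a free factor of $H_{I_1}$, with a complement that is a free product of conjugates of the $H_\eta$, $\eta \in I_1 \setminus I_0$. So $\alpha|_{H_{I_0}}$ extends to an automorphism of $H_{I_1}$ to which the first case applies.
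\end{proof}

\section{Flattening functions along lines} \label{sec:flattening}

This section does not involve $n$. Instead we use a large integer $N$, and the constants $C$ are independent of $N$. Put
\[
H_y = \{z \in G: |\pi_y(z)| \geq N\}, \qquad \mu = \frac{1}{N} \sum_{|j| < 4N} \delta_{w^j}.
\]
By (L3), a point $z$ belongs to only finitely many sets $H_y$.

\subsection{Preliminary estimates}

\begin{lemma} \label{lem:nesting}
Let $N$ be large. Suppose $y \neq y'$, $|q_y| \leq |q_{y'}|$, and $H_y \cap H_{y'} \neq \varnothing$. Then $|\pi_{y'}| \leq \Delta$ on $y$, and $\pi_y$ oscillates by at most $2\Delta$ on $H_{y'}$.
\end{lemma}

\begin{proof}
By (L2) with $z = e$, we have $|\pi_{y'}| \leq \Delta$ on $y$ or $|\pi_y| \leq \Delta$ on $y'$. In the first case, (L2) gives $|\pi_y(q_{y'}) - \pi_y(z)| \leq \Delta$ for all $z \in H_{y'}$, and we are done. In the second case, the same argument applied to $z \in H_y \cap H_{y'}$ gives $|\pi_{y'}(q_y)| \geq N - \Delta$. Then $[e,q_y]$ passes within $\Delta$ of $q_{y'}$ by (L3), and $d(q_{y'},q_y) \geq N/\Delta - 1$ by (L1). This contradicts $|q_y| \leq |q_{y'}|$.
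\end{proof}

\begin{lemma} \label{lem:pingpong}
If $\sG$ is a subcritical Green function and $\sG' = \sG 1_{G \setminus E}$, then $\norm{\mu * \sG' * \mu}_\lambda \to 0$ as $N \to \infty$.
\end{lemma}

\begin{proof}
We have $\norm{\mu}_1 \leq 8$, and $\sG'$ is a $\norm{\cdot}_\lambda$-limit of its restrictions to finite sets. So it suffices to treat $\mu * \delta_g * \mu$ for $g \notin E$. By (L2), the sets
\[
Z_1 = \{|\pi_E - \pi_E(g)| \leq \Delta\}, \qquad Z_2 = \{|\pi_{gE}| \leq \Delta\}
\]
cover $G$. Each point lies in at most $2\Delta+1$ of the sets $w^jZ_1$. Hence $\norm{\lambda(\mu) 1_{Z_1}} \leq C \norm{\mu}_2 \leq CN^{-1/2}$, where $1_{Z_1}$ acts by multiplication. Similarly $\norm{1_{Z_2} \lambda_g \lambda(\mu) \lambda_g^*} \leq CN^{-1/2}$. Therefore $\norm{\lambda(\mu) \lambda_g \lambda(\mu) \lambda_g^*} \leq CN^{-1/2}$.
\end{proof}

\begin{lemma} \label{lem:step}
There are $N_0$ and $\chi: G \to [0,1]$ with $|\nabla \chi| \in \cE(G)$ such that $\chi = 0$ on $\{\pi_E \leq -N_0\}$ and $\chi = 1$ on $\{\pi_E \geq N_0\}$.
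\end{lemma}

\begin{proof}
Let $a$ and $b$ range over these two sets. For large $N_0$, a geodesic $[a,b]$ contains a point $o$ with $|o| \leq \Delta$ and $d(o,a), d(o,b) \geq D$. Translating and truncating the functions in Definition \ref{def:subcritical}, we get $u_{a,b}: G \to [0,1]$ with $u_{a,b}(a) = 0$, $u_{a,b}(b) = 1$, and $|\nabla u_{a,b}| \leq \sum_{|o| \leq \Delta} \delta_o * \rho$. Take $\chi = \inf_a \sup_b u_{a,b}$.
\end{proof}

\subsection{The flattening procedure}

\begin{proposition} \label{prop:flatten}
Let $\rho_0 \in \cE(G)$. For every large $N$, there is $\rho_1 \in \cE(G)$ with the following property. Suppose we are given $u_0: G \to \R$ with $|\nabla u_0| \leq \rho_0$, a set $\mathcal{Y}$ of lines, and points $z_y \in H_y$ for $y \in \mathcal{Y}$. Then there is $u: G \to \R$ such that
\begin{enumerate}[(1)]
\item $u(z)$ is a convex combination of $u_0(z)$ and the numbers $u_0(z_y)$ for which $y \in \mathcal{Y}$ and $z \in H_y$;
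\item $u$ is constant on $\{|\pi_y| \geq 6N\}$ for each $y \in \mathcal{Y}$;
\item $|\nabla u| \leq \rho_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
List $\mathcal{Y}$ as $y_1, y_2, \dots$ with $|q_{y_i}|$ nondecreasing, and abbreviate the subscript $y_i$ to $i$. Assume $N \geq N_0$ and put
\[
\chi_i(z) = \frac{1}{N} \sum_{j=3N}^{4N-1} \left( \chi(w^{-j} q_i^{-1} z) + 1 - \chi(w^j q_i^{-1} z) \right).
\]
Then $0 \leq \chi_i \leq 1$, with $\chi_i = 0$ on $\{|\pi_i| \leq 2N\}$ and $\chi_i = 1$ on $\{|\pi_i| \geq 5N\}$. Define
\[
u_i = (1 - \chi_i) u_{i-1} + \chi_i \cdot u_{i-1}(z_i).
\]
At each point this sequence is eventually constant. Let $u$ be its limit.

(1) We prove more generally that, for each $i \geq 0$, the value $u(z)$ is a convex combination of $u_i(z)$ and the numbers $u_i(z_k)$ with $k > i$ and $z \in H_k$. Expand the recursion down to index $i$. A term $u_i(z_k)$ can occur only if there are indices $j_1 > \dots > j_m = k$ with $|\pi_{j_1}(z)| > 2N$ and $|\pi_{j_{l+1}}(z_{j_l})| > 2N$ for $l < m$. By Lemma \ref{lem:nesting}, $z \in H_{j_1} \subseteq \dots \subseteq H_{j_m}$, as required.

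(2) The function $u_i$ is constant on $\{|\pi_i| \geq 5N\}$. If $|\pi_i(z)| \geq 6N$ and $z \in H_k$ with $k > i$, then $|\pi_i(z_k)| \geq 5N$ by Lemma \ref{lem:nesting}. Now apply the statement just proved.

(3) Fix a subcritical Green function $\sG$ satisfying \eqref{eq:Ancona} such that $\rho_0 + |\nabla \chi| \leq C \sG$. Let $o_i = \osc(u_{i-1},H_i)$ be the oscillation of $u_{i-1}$ on $H_i$. Since $\chi_i$ vanishes outside $H_i$, for all $z, z'$,
\begin{equation} \label{eq:recursion}
|u_i(z) - u_i(z')| \leq |u_{i-1}(z) - u_{i-1}(z')| + o_i |\chi_i(z) - \chi_i(z')|.
\end{equation}

Suppose that $|\nabla \psi| \leq \sG(x^{-1}\,\cdot\,)$ and $|\pi_k(x)| \leq \Delta$. By (L3) and (L4), a geodesic from $x$ to any point of $H_k$ passes within $C$ of $q_k$. So \eqref{eq:Ancona} gives $\osc(\psi,H_k) \leq C \sG(x^{-1}q_k)$. This applies to $u_0$ with $x = e$. If $i < k$ and $\chi_i$ does not vanish on $H_k$, then by Lemma \ref{lem:nesting} it also applies to each translate of $\chi$ occurring in $\chi_i$, with $x = q_i w^{\pm j}$. In that case $x^{-1}q_k \notin E$, because $y_i \neq y_k$. With $\sG' = \sG 1_{G \setminus E}$, we conclude from \eqref{eq:recursion} that
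\[
o_k \leq C \sG(q_k) + C \sum_{i<k} o_i \, (\mu * \sG')(q_i^{-1} q_k).
\]
The points $q_i$ are distinct. So by induction on $k$, we have $o_k \leq \omega(q_k)$, where
\[
\omega = C \sG * \sum_{m \geq 0} (C \mu * \sG')^{*m}.
\]
For large $N$, Lemmas \ref{lem:pingpong} and \ref{lem:Green} show that $\omega \in \cE(G)$. Finally, \eqref{eq:recursion} gives $|\nabla u| \leq \rho_0 + C \omega * \mu * \sG =: \rho_1$.
\end{proof}

The next function describes the wall along which we will bend.

\begin{corollary} \label{cor:wall}
There is $v: G \to \R$ with $|\nabla v| \in \cE(G)$ such that
\begin{enumerate}[(1)]
\item $v$ is constant on each line other than $E$, and $v = 1_{\{\ell > 0\}}$ on $E$;
\item the functions $|\pi_y|$ are bounded on $\Omega := \supp |\nabla v|$, uniformly in $y$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop:flatten} to $u_0 = \chi$ and all lines other than $E$. By its conclusion (1) and Lemma \ref{lem:nesting}, $u = 1$ on $\{\pi_E \geq 6N\}$ and $u = 0$ on $\{\pi_E \leq -6N\}$. Together with conclusion (2), this shows that $|\pi_y| \leq 6N + \Delta$ on $\supp |\nabla u|$ for every line $y$.

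For $z$ in a line $y$, let $v(z) = u(zw^{\pm 6N})$. Here the sign is chosen so that $\pi_y$ increases by $6N$ if $\pi_y(z) > 0$, and decreases by $6N$ otherwise. Then (1) holds. Moreover, $|v - u|$, and hence $|\nabla v|$, is bounded by $|\nabla u| * p$ for a finitely supported $p$. This gives $|\nabla v| \in \cE(G)$, and (2) follows from (L1).
\end{proof}

\section{Dehn fillings of subcritical groups} \label{sec:inheritance}

We now show that flattened functions descend to $\bar G$, and that subcritical Green functions stay subcritical. For a function $c \geq 0$ on $G$, let $\bar c$ be the function on $\bar G$ obtained by summing over fibers.

\subsection{Short lifts and convolution norms}

Call $x \in G$ a \emph{$k$-short} lift of $\bar x$ if $|x| \leq |\bar x| + k$.

\begin{lemma} \label{lem:short}
Fix $k$ and let $n$ be large. If $x \neq x'$ are $k$-short lifts of the same element, then there is a line $y$ such that $\pi_y(x)$ and $\pi_y(x')$ have opposite signs and absolute values at least $0.3n$.
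\end{lemma}

\begin{proof}
By \eqref{eq:Greendlinger}, it suffices to show that $|\pi_y(x)| \leq 0.6n$ for all $y$. Suppose that $\pi_y(x) > 0.6n$; the other sign is symmetric. Write $q = q_y$ and $p = p_y(x)$. By (L3) and (L4),
\[
|x| \geq |q| + \nu \pi_y(x) + d(p,x) - C, \qquad |q w^{-n} q^{-1} x| \leq |q| + \nu |\pi_y(x) - n| + d(p,x) + C.
\]
So $\bar x$ has a lift of length at most $|x| - 0.2 \nu n + C$, a contradiction.
\end{proof}

\begin{lemma} \label{lem:norms}
If $f \geq 0$ is finitely supported and symmetric, then $\limsup_{n \to \infty} \norm{\bar f}_\lambda \leq \norm{f}_\lambda$.
\end{lemma}

\begin{proof}
Choose $\delta$ such that each side of a geodesic triangle in $G$ contains a vertex within $\delta$ of both other sides. Fix $k \geq 1$, and let $m = k \max\{1, |x| : x \in \supp f\}$. For $\gamma \in \bar G$, let $\Sigma(\gamma)$ consist of the elements $\gamma \bar z$, where $|z| \leq m$ and $z$ is within $\delta$ of a geodesic from $e$ to a $2m$-short lift of $\gamma^{-1}$.

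First, $\Sigma(\gamma)$ meets $\Sigma(\gamma \bar g)$ whenever $|g| \leq m$. Indeed, if $a$ is a shortest lift of $\gamma^{-1}$, then $g^{-1}a$ is a $2m$-short lift of $(\gamma \bar g)^{-1}$. If $z \in [e,g]$ is within $\delta$ of $[e,a]$ and $[g,a]$, then $\gamma \bar z$ lies in both sets.

Second, $|\Sigma(\gamma)| \leq Cm$ for large $n$, with $C$ independent of $m$. By hyperbolicity, it suffices to rule out three distinct $2m$-short lifts $x_1,x_2,x_3$ whose pairwise Gromov products at $e$ are at most $m + \delta$. Let $y_{ij}$ be the line given by Lemma \ref{lem:short} for $x_i,x_j$. Both $[e,x_i]$ and $[e,x_j]$ pass within $\Delta$ of $q_{y_{ij}}$, so $|q_{y_{ij}}| \leq m + C$. By (L1), every coordinate of $q_{y_{ij}}$ is at most $\Delta(m + C)$ in absolute value. So (L2) with $z = x_i$ forces $y_{ij} = y_{il}$ for large $n$. Thus the three lines coincide. This is impossible, since three numbers cannot have pairwise opposite signs.

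The sets $V_\zeta = \{\gamma: \zeta \in \Sigma(\gamma)\}$, $\zeta \in \bar G$, therefore cover $\bar G$ with multiplicity at most $Cm$, and any two points at distance at most $m$ lie in a common one. Each $V_\zeta$ lies in a ball of radius $m$. For large $n$, the compression to such a ball of right convolution by $\bar f^{*k}$ is the same as in $G$. So for $0 \leq \xi \in \ell^2(\bar G)$,
\[
\ip{\xi * \bar f^{*k}, \xi} \leq \sum_\zeta \ip{(\xi 1_{V_\zeta}) * \bar f^{*k}, \xi 1_{V_\zeta}} \leq Cm \norm{f}_\lambda^k \norm{\xi}_2^2.
\]
Hence $\limsup_n \norm{\bar f}_\lambda \leq (Cm)^{1/k} \norm{f}_\lambda$. Let $k \to \infty$.
\end{proof}

\subsection{Descent of separating functions}

\begin{proposition} \label{prop:inherit}
For all large $n$, the group $\bar G$ has the separation property in Definition \ref{def:subcritical}.
\end{proposition}

\begin{proof}
Let $\rho$ and $D$ be as in that definition for $G$. Fix $N > 10\Delta^2$ and $\rho_1$ as in Proposition \ref{prop:flatten} for $\rho_0 = \rho$. By Lemma \ref{lem:norms}, $\bar \rho_1 \in \cE(\bar G)$ for large $n$. Put $D_1 = 2\Delta + \diam \bar E$. Consider a geodesic of $\bar G$ through the identity, with both ends at distance at least $D + D_1$ from it. Lift it to a geodesic $[a,b]$ through $e$.

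We first find $o \in [a,b]$ with $|o| \leq D_1$ such that no line $y$ satisfies
\begin{equation} \label{eq:bad}
|\pi_y(a) - \pi_y(o)| \geq N \quad \text{and} \quad |\pi_y(b) - \pi_y(o)| \geq N.
\end{equation}
Suppose that $o = e$ fails because of a line $y$. By (L3), $\pi_y(a)$ and $\pi_y(b)$ have opposite signs, and there are $o' \in [a,e]$ and $o \in [e,b]$ within $\Delta$ of $p_y(a)$ and $p_y(b)$ respectively. Since $[a,b]$ projects to a geodesic, $|o| \leq d(\bar o', \bar o) \leq D_1$. By (L1), the line $y$ does not satisfy \eqref{eq:bad} for this $o$. Suppose that $y' \neq y$ does. As $o$ is within $\Delta$ of $y$, the second alternative of (L2) fails for both $z = a$ and $z = b$. The first alternative then gives $|\pi_y(a) - \pi_y(b)| \leq 2\Delta$, a contradiction.

Translate by $o^{-1}$. Now $a$ and $b$ are shortest lifts of $\bar a$ and $\bar b$, they have length at least $D$, and no $H_y$ contains both. Take $u_0$ with $u_0(a) = 0$, $u_0(b) = 1$, and $|\nabla u_0| \leq \rho$. Apply Proposition \ref{prop:flatten} to all lines, choosing $z_y = a$ if $a \in H_y$ and $z_y = b$ if $b \in H_y$. The resulting $u$ still has $u(a) = 0$ and $u(b) = 1$.

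If $0.3n \geq 6N$, then Lemma \ref{lem:short} shows that $u$ takes a single value $u'(\gamma)$ on all $2$-short lifts of $\gamma \in \bar G$. If $x$ is a shortest lift and $s \in S$, then $xs$ is $2$-short. So $|\nabla u'| \leq \bar \rho_1$. Translating back, we obtain the required function, with gradient bounded by $\sum_{|\gamma| \leq D_1} \delta_\gamma * \bar \rho_1 \in \cE(\bar G)$.
\end{proof}

\section{Transport along a Dehn filling} \label{sec:transport}

This section proves Theorem \ref{thm:filling} (2). We describe a family of laws joining $\bar G$ to $G$, solve the continuity equation for one cycle at a time, and then integrate the sum of the resulting vector fields.

Give $A$ the trace defined by normalized Lebesgue measure, and let $Y \in A$ be the identity function. Then $\tau(Y) = 0$, and $e^{\ii Y}$ is a Haar unitary that generates $A$. Let $I = \bar G / \bar E$. The target of the transport map is
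\[
\cM = L(\bar G) *_{L(\bar E)} (A \rtimes \bar E) = \cN \rtimes \bar G,
\]
where $\cN$ is the free product of the algebras $A_\eta = \lambda_\gamma A \lambda_\gamma^*$ for $\eta = \gamma \bar E \in I$.

\subsection{A family of laws}

Let $\cU$ be the unitary group of $A$, viewed as a discrete group. Let $\widetilde G = G *_E (\cU \rtimes E)$, and let $\widetilde R$ be the kernel of the map $\widetilde G \to \bar G$ that kills $\cU$. The quotient of the Bass--Serre tree by $\widetilde R$ is a star with central group $R$, edge groups $x\ip{w^n}x^{-1}$, and outer groups $x(\cU \times \ip{w^n})x^{-1}$ for $x \in T$. By Theorem \ref{thm:Dehn} (3),
\begin{equation} \label{eq:freeproduct}
\widetilde R = \mathop{*}_{x \in T} \, x (\cU \times \ip{w^n}) x^{-1}.
\end{equation}
For $\bt = (t_\eta) \in \R^I$, let $\tau_\bt$ be the free product of the positive definite functions
\[
x\, a w^{nk} x^{-1} \mapsto \tau(a e^{\ii k t_\eta Y}), \qquad a \in \cU,\ k \in \Z,\ \eta = \bar x \bar E.
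\]
When all $t_\eta = 1$, this restricts to the canonical trace of $R$.

Let $\cP = \C G *_{\C E} (A \rtimes E)$, where the crossed product and the free product are algebraic. This algebra is graded by $\bar G$, with $A$ in degree $e$. It is the quotient of $\C \widetilde G$ by the linear relations that hold in $A$, so $\tau_\bt$ descends to its degree $e$ part $\cP_e$. The natural homomorphism $\iota: \cP \to \cM$ satisfies $\tau \circ \iota = \tau_{\mathbf{0}}$ on $\cP_e$.

\subsection{The continuity equation}

Let $v$ and $\Omega$ be as in Corollary \ref{cor:wall}, and put
\[
c_g(x) = v(x^{-1}g) - v(x^{-1}), \quad \text{so that} \quad c_{gh}(x) = c_g(x) + c_h(g^{-1}x).
\]
Let $\Omega' = \{z: |\pi_y(z)| \leq 0.4n \text{ for all } y\}$. By \eqref{eq:Greendlinger}, the sets $x \Omega'$ are pairwise disjoint as $x$ ranges over a coset of $R$. Fix $L$ larger than the lengths of the defining relators of $G$ and of the elements of a finite generating set of $E$. By (L1) and (L3), for large $n$ the set $\Omega'$ contains the $L$-neighborhood of $\Omega$ and all geodesics from $e$ to $\Omega$.

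To switch on finitely many walls at a time, we introduce a parameter $\theta$ in the compact space $\Theta = [0,1]^{\bar G}$, on which $\bar G$ acts by left translation. Let $\Theta_0$ be the dense set of finitely supported $\theta$. Let $\widehat \cP$ be the direct sum over $\gamma \in \bar G$ of the spaces of functions $\Theta_0 \to \cP_\gamma$, with product
\[
(pq)(\theta) = p(\theta)\, q(\gamma^{-1} \theta) \quad \text{for } p \text{ of degree } \gamma.
\]
This algebra contains $\cP$ as the constant functions, and it contains the element $\sY(\theta) = \theta(e) Y$. Define a derivation $\sD: \cP \to \widehat \cP$ by
\begin{equation} \label{eq:derivation}
\sD a = 0 \quad (a \in A), \qquad \sD g = \ii \sum_{x \in G} c_g(x)\, x \sY x^{-1} g \quad (g \in G).
\end{equation}
The sum is finite at each $\theta \in \Theta_0$, because $(x \sY x^{-1})(\theta) = \theta(\bar x) x Y x^{-1}$, and for $s \in S$ the support of $c_s$ meets each coset of $R$ at most once. The two formulas are compatible with the relations of $A \rtimes E$: for $h \in E$, the function $c_h$ is supported in $E$, so $(\sD h)(\theta) \in \C Y h$.

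Write $\sD_\theta p = (\sD p)(\theta)$; this is linear in $\theta$. The formula $(\sD p)(\theta) = \sD_\theta(p(\theta))$ extends $\sD$ to a derivation of $\widehat \cP$. Define $\ba(\theta) \in \R^I$ by $a_\eta(\theta) = \sum_{\gamma \in \eta} \theta(\gamma)$.

\begin{lemma} \label{lem:continuity}
For $\theta \in \Theta_0$, we have $\sD_\theta(w^n) = \ii a_{\bar E}(\theta) Y w^n$, and
\[
\tau_\bt(\sD_\theta p) = \frac{d}{dt} \Big|_{t=0} \tau_{\bt + t \ba(\theta)}(p) \quad \text{for } p \in \cP_e,\ \bt \in \R^I.
\]
\end{lemma}

\begin{proof}
We may assume that $\theta = \delta_\gamma$ and $p \in \widetilde R$. We integrate $\sD_\theta$ explicitly. For adjacent $z, z' \in G$, put
\begin{equation} \label{eq:bending}
K_t(z,z') = \prod_{x:\, \bar x = \gamma} x\, e^{\ii t (v(x^{-1}z') - v(x^{-1}z)) Y} x^{-1} \in \widetilde R.
\end{equation}
A path of length at most $L$ meets at most one of the sets $x\Omega$ with $\bar x = \gamma$. So at most one factor is nontrivial, and the product of $K_t$ around any defining relator is trivial. Thus $K_t$ extends to $G \times G$ with
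\[
K_t(z,z') K_t(z',z'') = K_t(z,z''), \qquad K_t(rz,rz') = r K_t(z,z') r^{-1} \quad (r \in R),
\]
and \eqref{eq:bending} remains true when $d(z,z') \leq L$.

By Corollary \ref{cor:wall} (1), we have $K_t(z,zh) \in z \cU z^{-1}$ for $h \in E$, and this element is trivial unless $\bar z \in \gamma \bar E$. If $z = x_0 h$ with $\bar x_0 = \gamma$ and $h \in E$, then only $x \in x_0 \ip{w^n}$ contribute. Their increments along the line from $z$ to $zw^n$ add up to $\pm 1$, where $hwh^{-1} = w^{\pm 1}$. Since $hYh^{-1} = \pm Y$ with the same sign,
\begin{equation} \label{eq:period}
K_t(z,zw^n) = z e^{\ii t Y} z^{-1} \quad \text{if } \bar z \in \gamma \bar E.
\end{equation}

Define
\[
\beta_t(r) = K_t(e,r)\, r \quad (r \in R), \qquad \beta_t(zaz^{-1}) = K_t(e,z)\, z a z^{-1} K_t(e,z)^{-1} \quad (z \in T,\ a \in \cU).
\]
The first formula is a homomorphism on $R$, and it gives
\[
\beta_t(z w^n z^{-1}) = K_t(e,z) \bigl( K_t(z,zw^n)\, z w^n z^{-1} \bigr) K_t(e,z)^{-1}.
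\]
So by \eqref{eq:freeproduct}, $\beta_t$ is a well-defined endomorphism of $\widetilde R$. It equals $\alpha_t \circ \alpha_t'$, where $\alpha_t$ acts on each free factor by a conjugation, and $\alpha_t'$ is the automorphism that replaces $w^n$ by $e^{\ii tY} w^n$ in the factor indexed by $\gamma \bar E$. Since $G = RTE$, the formula for $\beta_t(zaz^{-1})$ holds for every $z \in G$.

We check that $\beta_t$ is invertible. Let $z, z'$ be adjacent with $z \in x \Omega$ and $\bar x = \gamma$. A geodesic $[x,z]$ stays in $x\Omega'$, so $K_{t'}(x,z)$ lies in the abelian group $x \cU x^{-1}$, as does $K_t(z,z')$. Hence
\[
\beta_{t'}(K_t(z,z')) = K_{t'}(e,z) K_t(z,z') K_{t'}(e,z)^{-1} = K_{t'}(e,z) K_{t+t'}(z,z') K_{t'}(e,z')^{-1}.
\]
The equality of the outer terms is trivial for the remaining edges, and it extends to all pairs $z,z'$ by telescoping. It follows that $\beta_{t'} \circ \beta_t = \beta_{t+t'}$. Thus $\beta_t$ and $\alpha_t$ are automorphisms.

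By Lemma \ref{lem:conjugating}, $\tau_\bt \circ \beta_t = \tau_\bt \circ \alpha_t' = \tau_{\bt + t\ba(\theta)}$. Now $\beta_t(p)$ is a fixed word with finitely many factors $e^{\ii t c Y}$ inserted, and its derivative at $t = 0$ is $\sD_\theta p$ by \eqref{eq:derivation} and \eqref{eq:bending}. This proves the second claim. The first follows from \eqref{eq:period}.
\end{proof}

\subsection{A Banach algebra of majorized series}

As in \cite{GS2014}, we solve the transport equation in a Banach algebra of series. Our norm is of $\ell^2$ type and is modeled on Haagerup's inequality \cite{Haagerup1979}.

Consider finite words in the alphabet $I$ in which consecutive letters differ. Let $\cL$ be the Banach space of real functions $\xi$ on these words with $\norm{\xi}_\cL = \sum_k 4^k \norm{\xi_k}_2 < \infty$, where $\xi_k$ is the restriction to words of length $k$. Let $\cL_0$ be the subspace of functions vanishing at the empty word. Define
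\[
(\xi \star \zeta)(\mathbf{y}) = \sum_{\mathbf{y} = \mathbf{p}\mathbf{q}} \sum_{\mathbf{c}} \xi(\mathbf{p}\mathbf{c}) \zeta(\check{\mathbf{c}} \mathbf{q}) + 2 \sum_{\mathbf{y} = \mathbf{p} \eta \mathbf{q}} \sum_{\mathbf{c}} \xi(\mathbf{p} \eta \mathbf{c}) \zeta(\check{\mathbf{c}} \eta \mathbf{q}).
\]
Here $\eta$ is a letter, $\check{\mathbf{c}}$ is the reverse of $\mathbf{c}$, and inadmissible words contribute zero. If the lengths of $\mathbf{p}$, $\mathbf{q}$, $\mathbf{c}$ are fixed, each inner sum has $\ell^2$ norm at most $\norm{\xi_k}_2 \norm{\zeta_l}_2$ for the relevant $k,l$, by the Cauchy--Schwarz inequality. Since $(1 + 2/4) \sum_{j \geq 0} 16^{-j} < 2$, we get $\norm{\xi \star \zeta}_\cL \leq 2 \norm{\xi}_\cL \norm{\zeta}_\cL$.

Let $b$ belong to the algebraic tensor product of $C(\Theta)$ with the algebraic free product of the $A_\eta$. For each word $\mathbf{y} = \eta_1 \cdots \eta_k$, it has a component $b_{\mathbf{y}}(\theta)$ in the tensor product of the spaces $A_{\eta_j} \ominus \C$. Let $[b](\mathbf{y})$ be the supremum over $\theta$ of the projective tensor norm of $b_{\mathbf{y}}(\theta)$. To multiply two reduced words in a free product, one contracts adjacent letters using $\tau$, and then either concatenates what remains or merges two letters $a, a'$ into $aa' - \tau(aa')$. Therefore
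\begin{equation} \label{eq:majorant}
[bb'] \leq [b] \star [b'].
\end{equation}

Let $\cB$ be the completion for the norm $\norm{b}_\cB = \norm{[b]}_\cL$. Then $\norm{bb'}_\cB \leq 2 \norm{b}_\cB \norm{b'}_\cB$, the adjoint is isometric, and the constant term $b \mapsto b_\varnothing \in C(\Theta)$ is tracial. Applying $|\tau(b(\theta))| \leq \norm{b}_\cB$ to powers of $b^*b$ gives $\norm{b(\theta)}_\infty \leq 2 \norm{b}_\cB$. So each $b \in \cB$ defines a continuous function $\Theta \to \cN$.

The group $\bar G$ acts on $\cB$ by $(\sigma_\gamma b)(\theta) = \lambda_\gamma b(\gamma^{-1}\theta) \lambda_\gamma^*$. It also acts on $\cL$ by permuting words, and $[\sigma_\gamma b] = \sigma_\gamma [b]$. Nonempty words have finite stabilizers. So for $k \geq 1$, the representation on $\ell^2$ of the words of length $k$ is contained in a multiple of the regular representation. Thus for finitely supported $f \geq 0$ on $G$,
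\begin{equation} \label{eq:tempered}
\Bigl\lVert \sum_x f(x) \sigma_{\bar x} \Bigr\rVert_{\cL_0 \to \cL_0} \leq \norm{\bar f}_\lambda.
\end{equation}

\subsection{The flow}

By Lemma \ref{lem:Green}, choose $f$ with $\norm{f}_\lambda < 1/4$, $S \subseteq S_1 := \supp f$, and $|\nabla v| \leq C \sG_f$. For $s \in S_1$, we then have $c_s = m_s \sG_f$ with $m_s$ a bounded real function. By Lemma \ref{lem:norms}, $\norm{\bar f}_\lambda < 1/2$ for large $n$.

Let $V = (V_s)_{s \in S_1}$ be a tuple of invertible elements of $\cB$. Put $U_s = V_s \lambda_{\bar s}$ in the algebraic crossed product $\cB \rtimes \bar G$. For a word $\omega = s_1 \cdots s_k$ over $S_1$, put $U_\omega = U_{s_1} \cdots U_{s_k}$ and $f(\omega) = f(s_1) \cdots f(s_k)$, and let $x_\omega \in G$ be the element it represents. Define
\[
X_s(V) = \sum_\omega m_s(x_\omega) f(\omega)\, U_\omega \sY U_\omega^{-1}.
\]

\begin{lemma} \label{lem:field}
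There is $\epsilon_0 > 0$, independent of $n$, such that on the ball $\max_s \norm{V_s - 1}_\cB < \epsilon_0$, this series, summed in order of word length, converges uniformly to a holomorphic map with $\norm{X_s(V)}_\cB \leq C$.
\end{lemma}

\begin{proof}
Write $V_s = 1 + p$ and $V_s^{-1} = 1 + p'$, so that $p$ and $p'$ have norm at most $C\epsilon_0$. If $b \in \cB$ has zero constant term, then so does $U_s b U_s^{-1} = (1+p) \sigma_{\bar s}(b) (1+p')$. Expand this product, apply \eqref{eq:majorant}, and discard the empty word. We obtain
\[
[U_s b U_s^{-1}] \leq (\sigma_{\bar s} + Q_s) [b],
\]
where $Q_s$ is a positivity preserving linear operator on $\cL_0$ of norm at most $C \epsilon_0$. By \eqref{eq:tempered}, the operator $Q = \sum_s f(s) (\sigma_{\bar s} + Q_s)$ has norm at most $3/4$ if $\epsilon_0$ is small. Since $\tau(Y) = 0$, the terms with $\omega$ of length $k$ are together majorized by $C Q^k [\sY]$.
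\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filling} (2)]
By Lemma \ref{lem:field} and Cauchy's estimates, the equation
\begin{equation} \label{eq:ODE}
\frac{d}{dt} V_s = \ii X_s(V) V_s, \qquad V_s(0) = 1,
\end{equation}
has a right side that is bounded and Lipschitz on the ball of radius $\epsilon_0/2$, uniformly in $n$. So it has a holomorphic solution on a disk $|t| < t_0$, with $t_0$ independent of $n$ and $\norm{V_s(t) - 1}_\cB \leq C|t|$. For real $t$, the tuple $((V_s^*)^{-1})_s$ solves the same equation, so $V_s(t)$ is unitary.

\emph{Taylor series.} Define $\widehat \cM$ in the same way as $\widehat \cP$, with $\cN \lambda_\gamma$ in place of $\cP_\gamma$. Both $\cB \rtimes \bar G$ and $\widehat \cP$ map homomorphically to $\widehat \cM$, the latter through $\iota$. Since $\sD$ is a derivation, $\Pi = \iota \circ \exp(t\sD)$ is a homomorphism from $\widehat \cP$ to formal power series over $\widehat \cM$. It fixes $\sY$. We claim that the image of $U_s(t)$ has Taylor series $\Pi(s)$.

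Suppose this holds modulo $t^k$. Then $U_\omega \sY U_\omega^{-1} \equiv \Pi(x_\omega \sY x_\omega^{-1})$ modulo $t^k$. We may take Taylor coefficients term by term in the series for $X_s$, and $\sum_{\omega: x_\omega = x} f(\omega) = \sG_f(x)$. So at each $\theta \in \Theta_0$,
\[
\frac{d}{dt} U_s \equiv \ii \sum_x c_s(x) \Pi(x \sY x^{-1} s) = \Pi(\sD s) = \frac{d}{dt} \Pi(s) \pmod{t^k}.
\]
This proves the claim by induction. Hence $U_\omega(t)(\theta)$ has Taylor series $\sum_k t^k \iota(\sD_\theta^k x_\omega)/k!$ for every word $\omega$ and every $\theta \in \Theta_0$.

\emph{The law.} It follows that $U_\omega(t)(\theta)$ depends only on $g = x_\omega$, and we denote it by $U_g(t)(\theta)$. For fixed $r \in R$, the number $\tau_\bt(r)$ is an entire function of finitely many coordinates of $\bt$. Iterating Lemma \ref{lem:continuity} therefore gives
\[
U_{w^n}(t)(\theta) = e^{\ii t a_{\bar E}(\theta) Y}, \qquad \tau(U_r(t)(\theta)) = \tau_{t \ba(\theta)}(r).
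\]
By continuity in $\theta$, all these statements hold on the whole of $\Theta$.

Take the $\bar G$-invariant point $\theta \equiv 1$ and the time $t_1 = 1/|\bar E| \leq 1/n$. We obtain a homomorphism $g \mapsto W_g := U_g(t_1)(1)$ from $G$ to the unitary group of $\cM$, with
\[
W_g \in \cN \lambda_{\bar g}, \qquad W_{w^n} = e^{\ii Y}, \qquad \norm{W_s - \lambda_{\bar s}}_\infty \leq C/n.
\]
We have $\tau(W_g) = 0$ for $g \notin R$ by the first property. The same holds for $g \in R \setminus \{e\}$, because all coordinates of $t_1 \ba(1)$ equal $1$. So $\lambda_g \mapsto W_g$ extends to a trace-preserving embedding $\Psi: L(G) \to \cM$.

\emph{Surjectivity.} The image $\cM_1$ of $\Psi$ contains $e^{\ii Y}$, and hence it contains $A$. Consider the set of tuples $V$ such that $V_s(1) \lambda_{\bar s} \in \cM_1$ for all $s$, where $V_s(1)$ now denotes the value at $\theta \equiv 1$. This is a closed linear subspace of $\cB^{S_1}$, and it contains the solution at time $t_1$. The right side of \eqref{eq:ODE} is tangent to it, because $X_s$ is a limit of polynomials in $\sY$ and the $U_{s'}^{\pm 1}$. By Picard iteration backwards from $t_1$, the solution at time $0$ also lies in this subspace. So $\lambda_{\bar s} \in \cM_1$ for all $s \in S$, and $\cM_1 = \cM$.
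\end{proof}

\section{Isomorphisms and torsion quotients} \label{sec:isomorphisms}

\subsection{Absorbing the extra variable} \label{subsec:absorption}

\begin{proof}[Proof of Theorem \ref{thm:filling} (1)]
By Theorem \ref{thm:Dehn} and Proposition \ref{prop:inherit}, it remains to show that $\bar G$ is ICC, which also makes it non-elementary. An ICC hyperbolic group is not inner amenable \cite{DGO2017}. Through $\Psi$, this means that
\[
\norm{x - \tau(x)}_2 \leq C \sum_{s \in S} \norm{[W_s,x]}_2 \quad \text{for } x \in \cM.
\]
If $x$ commutes with $L(\bar G)$, the right side is at most $(C/n) \norm{x - \tau(x)}_2$. So $L(\bar G)' \cap \cM = \C$ for large $n$. Thus $L(\bar G)$ is a factor, and $\bar G$ is ICC since it is nontrivial.
\end{proof}

\begin{lemma} \label{lem:corner}
Let $k = |\bar E|$. The inclusion $L(\bar G) \subseteq \cM$ is isomorphic to $M_k(\C) \otimes Q \subseteq M_k(\C) \otimes (Q * L(\F_k))$ for some $\mathrm{II}_1$ factor $Q$.
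\end{lemma}

\begin{proof}
Trace-preserving embeddings of $L(\bar E)$ into a $\mathrm{II}_1$ factor are unitarily conjugate. So we may write $L(\bar G) = M_k(\C) \otimes Q$, with $L(\bar E) \subseteq M_k(\C)$ given by the regular representation. Then $\cM = M_k(\C) \otimes Q_1$ for some $Q_1 \supseteq Q$.

The algebra $A$ is generated by a standard semicircular element $Z$ that is an odd function of $Y$. The conjugates of $Z$ by representatives of $I$ form a free semicircular family. Hence $Z$ is an $L(\bar G)$-valued semicircular element \cite{Shl1999} with covariance
\[
\kappa(x) = \sum_{h \in \bar E} \varepsilon(h) \tau(x \lambda_h^*) \lambda_h, \quad \text{where } \lambda_h Y \lambda_h^* = \varepsilon(h) Y.
\]
The map $\kappa$ factors through $\id \otimes \tau$ and takes values in $M_k(\C)$. So the real and imaginary parts of the matrix entries of $Z$ form a $Q$-valued semicircular family whose covariances are multiples of $\tau$. That is, they form a scalar semicircular family free from $Q$. Together with $Q$, they generate $Q_1$.

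The dimension of their span is the rank of the Choi matrix of $\kappa|_{M_k(\C)}$. This map is the conditional expectation onto $L(\bar E)$ followed by a unitary conjugation. So the rank is $\dim(L(\bar E)' \cap M_k(\C)) = k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filling} (3)]
Call a $\mathrm{II}_1$ factor \emph{absorbing} if it is isomorphic to $P * L(\F_\infty)$ for some $\mathrm{II}_1$ factor $P$. This property passes to amplifications, by the formula $(P * L(\F_\infty))^t \cong P^t * L(\F_\infty)$ of Dykema and R\u{a}dulescu \cite{DR2000}. By \cite{OpenAI2026}, $L(\F_k) \cong L(\F_\infty)$ for all $k \geq 2$. So part (2) and Lemma \ref{lem:corner} show that the factor of every subcritical ICC hyperbolic group is absorbing. By part (1), this applies to $\bar G$. Hence the factor $Q$ in Lemma \ref{lem:corner} has the form $P * L(\F_\infty)$.

For each $j$, there is an isomorphism $\F_\infty \to \F_\infty * \F_k$ that fixes the first $j$ generators. So the inclusion $Q \subseteq Q * L(\F_k)$ is a pointwise $\norm{\cdot}_2$-limit of isomorphisms, and the same is then true of $L(\bar G) \subseteq \cM$. Choose an isomorphism $L(\bar G) \to \cM$ that moves each $\lambda_{\bar s}$ by at most $1/n$, and compose it with $\Psi^{-1}$.
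\end{proof}

\subsection{Passing to the limit} \label{subsec:limit}

We need one more fact, which is also the basis of the simplicity argument in \cite{OT2013}. If $G$ is an ICC hyperbolic group and $H$ is a nontrivial normal subgroup, then every coset of $H$ contains an element $w$ of infinite order with $E(w) = \ip{w}$; see \cite[\S 3]{OT2013} and \cite[\S 3]{MO2010}. The way we keep generation in the limit is a standard nested-ball argument, used for instance in \cite{Shl2026}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal{X}$ be the space of pairs of unitaries in $L(\F_2)$, which is complete in the $L^2$ metric. Fix a $\norm{\cdot}_2$-dense sequence $(x_j)$ in $L(\F_2)$. We construct successive Dehn fillings $\F_2 = G_0 \to G_1 \to \cdots$, all subcritical, ICC, and hyperbolic. Along with them we construct isomorphisms $\Phi_k: L(G_k) \to L(\F_2)$ and nested closed balls $\cO_k \subseteq \mathcal{X}$ of positive radius. The center $V^{(k)}$ of $\cO_k$ is the image under $\Phi_k$ of the two generators. We start with $\Phi_0 = \id$ and a radius less than $\epsilon$.

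Suppose we are given $G_{k-1}$ and $w \in G_{k-1}$ as in Theorem \ref{thm:filling}. For every large $n$, that theorem provides $G_k = G_{k-1}/\ip{\!\ip{w^n}\!}$ and $\Phi_k$ such that $V^{(k)}$ is in the interior of $\cO_{k-1}$. Choose $\cO_k \subseteq \cO_{k-1}$ of radius at most $1/k$, so small that every $V \in \cO_k$ satisfies the following:
\begin{enumerate}[(a)]
\item $x_1, \dots, x_k$ are within $1/k$ of $\mathrm{W}^*(V)$;
\item $w(V)^j \neq 1$ for $0 < j < n$, where $w$ is represented by a fixed word.
\end{enumerate}
This is possible because both conditions are open, $V^{(k)}$ generates $L(\F_2)$, and $w$ has order $n$ in $G_k$.

We choose the elements $w$ as follows. Run through an enumeration of $\F_2$, and for each $g$ do these steps in the current group.
\begin{enumerate}[(i)]
\item If $g$ has infinite order, fill along a power $w$ of $g$ with $\ip{w}$ normal in $E(w)$. Otherwise perform an arbitrary filling.
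\item For $j = 1,2$, do the following twice, as long as $g$ remains nontrivial. Pick $w \in a_j \ip{\!\ip{g}\!}$ with $E(w) = \ip{w}$, and fill along $w$ with a prime exponent that has not been used before.
\end{enumerate}

Let $\Gamma$ be the direct limit of the $G_k$, and let $V$ be the point of $\bigcap_k \cO_k$. For $g \in \F_2$, the number $\tau(g(V)) = \lim_k \tau(g(V^{(k)}))$ is $1$ if $g$ is trivial in $\Gamma$ and $0$ otherwise. So $V$ defines a trace-preserving embedding $\Phi: L(\Gamma) \to L(\F_2)$, which is onto by (a). It moves the generators by less than $\epsilon$, since $V \in \cO_0$. In particular, $\Gamma$ is infinite.

By (i), $\Gamma$ is a torsion group. If $g$ is nontrivial in $\Gamma$, then by (ii) the order of each generator in $\Gamma/\ip{\!\ip{g}\!}$ divides two different primes. So this quotient is trivial, and $\Gamma$ is simple.

Finally, at each of the infinitely many steps we can choose between two different exponents. By (b), the chosen exponent is the order of $w$ in $\Gamma$. So we obtain continuum many different kernels of $\F_2 \to \Gamma$. A countable group has only countably many generating pairs, so there are continuum many isomorphism classes.
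\end{proof}

\section{Further remarks} \label{sec:remarks}

Theorem \ref{thm:filling} cannot hold for all hyperbolic groups. If $G$ has property (T), then its law is at a Wasserstein distance bounded below from the laws of all its proper quotients \cite[\S 5.5]{GJNS}, so the estimates in (2) and (3) fail.

The exponents in the proof of Theorem \ref{thm:main} tend to infinity, and we have no control on their growth. We do not know whether a group of bounded exponent can have a free group factor as its von Neumann algebra.

The result of \cite{Shl2026} for surface groups was motivated by their treeability. Our transport has no evident counterpart for equivalence relations, because it superposes infinitely many walls with real weights that are only square summable. We do not know whether the groups in Theorem \ref{thm:main} are measure equivalent to $\F_2$.

\end{document}
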